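\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.\ }}{\hspace*{\fill}$\Box$\par\medskip}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\Var}{{\mathcal V}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}

\begin{document}

\title{Computing smooth real points and the real dimension by continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X\subset\bR^N$ be defined by arbitrary polynomials of degree at most $d$. We show that one homotopy with at most $(2d-1)^N$ paths finds, for every $k$, a point on each connected component of the set where $X$ has local dimension at least $k$. For integer input, we give a randomized algorithm which finds a smooth point of maximal dimension on each connected component of $X$, and a deterministic algorithm for the dimension. Both take time polynomial in $d^N$ and the input size. For semi-algebraic sets defined by $n$ polynomials, the dimension is computed deterministically with $(nd)^N$ in place of $d^N$. This answers a question of Koiran and Vorobjov in the bit model.
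\end{abstract}

\section{Introduction}

A sample point shows that a real algebraic set is nonempty, but it may show little else. It can be singular, or lie on a curve attached to a surface. In problems such as the mobility of mechanisms, one also wants the dimension of each connected component and a smooth point exhibiting it.

Consider $n$ polynomials of degree at most $d$ in $N$ variables. Critical point methods, which go back to Seidenberg \cite{Seidenberg}, find a point on each connected component of their real zero set with complexity $d^{O(N)}$ \cite{BPR}. Hauenstein \cite[Thm.~5]{H} turned the method of \cite{RRS} into a homotopy. Under four hypotheses on its start points and paths, its endpoints meet every real connected component contained in a given complex solution set of pure codimension $n$. General systems are reduced to a sum of squares, with a bound of $2dN(2d-1)^{N-1}$ paths. Nothing is asserted about smoothness or local dimension at the endpoints.

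Harris, Hauenstein, and Szanto \cite{HHS} compute smooth points using deflation, at a cost which grows with the number of deflation steps. Even for the dimension $k$ alone, the established bound is $(nd)^{O(k(N-k))}$, whose exponent is quadratic in $N$ in the worst case \cite{BS,BPRdim,Koiran,Vorobjov}. Koiran and Vorobjov asked whether $(nd)^{O(N)}$ is possible. A probabilistic algorithm with that bound was announced in the 2013 preprint \cite{ST}. However, the later article \cite{LS} gives the quadratic exponent as the state of the art, and \cite{HHS} lists the problem as open. We do not use \cite{ST}.

We strengthen Hauenstein's theorem in two steps. Theorem~\ref{thm:homotopy} removes the hypotheses and controls the local dimension at the endpoints. Theorem~\ref{thm:main} computes dimensions and smooth points with an exponent linear in $N$. Its proof detects dimension by a volume. We show that a nonzero volume cannot be too small, and that volumes can be computed quickly to the precision needed.

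Several ingredients come from earlier work. Penalty functions were used for real sample points by Wu, Chen, and Reid \cite{WCR}. Lairez and Safey El Din \cite{LS} related dimension to critical values through mod 2 homology. Volumes were computed from Picard--Fuchs equations in \cite{LMS}, and periods by continuation from a Fermat hypersurface in \cite{Sertoz}. Lemma~\ref{lem:reduce} is a form of Griffiths--Dwork reduction, as in \cite{BLS,PT}, and our treatment of sign conditions follows \cite{BPReuler}.

This section continues with the background results we need. Section~\ref{sec:real} states the two theorems and proves the first. Sections~\ref{sec:int} and~\ref{sec:vol} treat integrals and volumes, Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:ex} contains examples.

\subsection{Real algebraic sets and local dimension}

For a real polynomial system $f$, let $X=\Var_\bR(f)$ be its set of real roots. The {\em local dimension} $\dim_xX$ is the dimension of a small neighborhood of $x$ in $X$. The sets
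$$X_k=\{x\in X~|~\dim_xX\geq k\}$$
are closed and semi-algebraic. We call $x$ a {\em smooth point of dimension $k$} if $X$ is a real analytic $k$-dimensional submanifold near $x$. If $\dim X=k$, the $k$-simplices of a locally finite triangulation of $X$ sum to a mod 2 cycle with support $X_k$ \cite[Chap.~11]{BCR}.

We write $\chi$ for the Euler characteristic with compact supports. It is additive on semi-algebraic sets, and it counts the points of a finite set. The {\em realization} of a sign condition $\sigma\in\{0,1,-1\}^n$ is the set where each $f_i$ has sign $\sigma_i$.

\subsection{Sizes and elimination}

The {\em size} of a rational number is its bit length, and {\em time} means bit operations. Each complexity statement has a parameter $L$. The symbol $\poly$ denotes a quantity bounded by $L^c$, where the absolute constant $c$ may change at each occurrence. An algorithm which chooses such a quantity takes $L^c$ for a sufficiently large $c$. A polynomial is {\em small} if its degree and coefficient sizes are $\poly$. Algebraic points are given by real univariate representations \cite{BPR}. We use the following results, with $d\geq2$.

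\begin{enumerate}
\item[(E1)] Call a prenex formula {\em short} if it has $O(N)$ variables, one quantifier block together with at most one further quantified variable, and $O(1)$ polynomials of degree $O(d)$ and coefficient size $\tau$. Put $L=\tau d^N$. A short sentence can be decided in time $\poly$. A short formula is equivalent to a quantifier-free formula in $2^\poly$ small integer polynomials \cite[Thms.~1.1 and~1.2]{Renegar}. If the set it defines has empty interior, each of its points is therefore a root of one of these polynomials which is not identically zero.

\item[(E2)] For $n$ polynomials of degree at most $d$ and coefficient size $\tau$, there are $(nd)^{O(N)}$ nonempty realizations of sign conditions. They can be listed, with a point in each, in time $(\tau(nd)^N)^{O(1)}$ \cite[Chap.~13]{BPR}.

\item[(E3)] Let $S\subset\bR^j\times\bR^q$ have dimension at most $j$ and be defined by a first order formula with $O(N)$ variables and $O(N)$ polynomials of degree $O(d)$. Cylindrical decomposition \cite[Chaps.~5 and~11]{BPR} gives a nonzero polynomial $h$ on $\bR^j$ of degree $(Nd)^{2^{O(N)}}$ such that, over each connected component of $\{h\neq0\}$, the set $S$ is a finite disjoint union of graphs of analytic maps. In particular, if $q=0$ and $S$ has empty interior, then $h$ vanishes on $S$. We never compute $h$, and use only $\log\deg h\leq d^{O(N)}$.

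\item[(E4)] Let $X$ be defined by one polynomial of degree $O(d)$ and coefficient size $\tau$, and put $L=\tau d^N$. A point of $X$ of norm at most $2^\poly$ has distance at least $2^{-\poly}$ from every connected component not containing it \cite[Thm.~2]{JPT}.

\item[(E5)] Let $h\neq0$ have degree at most $\delta$, where $\delta\geq1$, and let $Q\subset\bR^j$ be a cube of side $\rho$. The points where $|h|\leq\epsilon\sup_Q|h|$ fill a fraction at most $4j\epsilon^{1/\delta}$ of $Q$ \cite{BG}. The points within distance $\epsilon\rho$ of $\Var_\bR(h)$ fill a fraction at most $(2j\delta)^{O(j)}\epsilon$ \cite{BL}.
\end{enumerate}

\subsection{Residues and the Hodge norm}

Let a form $P$ of degree $m$ define a smooth hypersurface $Y\subset\bP^N$. Put
$$\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\cdots\widehat{dx_i}\cdots\wedge dx_N,\qquad \ell_b=bm-N-1.$$
For $g$ homogeneous of degree $\ell_b$, the class $\Res(g\Omega/P^b)$ lies in the primitive part of $H^{N-1}(Y,\bC)$. It is $1/(2\pi i)$ times the integral along the circles bounding a tubular neighborhood of $Y$. The {\em Hodge norm} $\|\cdot\|$ of a primitive class is the least $L^2$ norm of a closed representative in the Fubini--Study metric. The cup product is nondegenerate on primitive classes and satisfies $|\langle\alpha,\alpha'\rangle|\leq\|\alpha\|\|\alpha'\|$.

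\begin{enumerate}
\item[(H1)] For $b\geq2$, the forms $(\sum h_i\partial_iP)\Omega/P^b$ and $(\sum\partial_ih_i)\Omega/((b-1)P^{b-1})$ differ by an exact form on $\bP^N\setminus Y$. Bases of the degree $\ell_b$ parts of $\bC[x]/(\partial_0P,\dots,\partial_NP)$, for $1\leq b\leq N$, give by residues a basis of primitive cohomology. In a family, the Gauss--Manin connection acts by differentiating the rational form \cite{Griffiths}.

\item[(H2)] The product $\langle\Res(g\Omega/P^b),\Res(g'\Omega/P^{b'})\rangle$ is $0$ if $b+b'\leq N$ and is $c_b\lambda(gg')$ if $b+b'=N+1$ \cite{CG}. Here $\lambda$ is the unique linear functional in degree $(N+1)(m-2)$ which vanishes on the Jacobian ideal and is $1$ on the Hessian determinant. Up to a sign and a power of $2\pi i$, the constant $c_b$ is $m(m-1)^{N+1}/((b-1)!(b'-1)!)$. We use only $|c_b|\geq(mN)^{-O(N)}$.

\item[(H3)] Suppose a family is smooth over $|s-s_0|<4\rho$ and its primitive cohomology has rank $\mu$. Then every flat section $\alpha$ satisfies $\|\alpha(s_0)\|\leq\exp(O(\mu^{3/2}))\|\alpha(s)\|$ for $|s-s_0|\leq2\rho$. Indeed, the derivative of $\log\|\alpha\|$ is bounded by an absolute multiple of the norm of the Higgs field. On the punctured unit disk, this norm is at most $\frac12\binom{\mu+1}{3}^{1/2}/(|t|\,|\log|t||)$. This is Simpson's basic estimate with the constant of \cite[Chap.~2]{SS}. Apply it to disks of radius $\rho$ at $|t|=1/2$ and integrate.
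\end{enumerate}

\subsection{Trackable paths}

A root of $H(x,1)$ is {\em trackable} if it continues to a smooth path of nonsingular roots of $H(x,t)$ for $t\in(0,1]$. A finite limit of such a path as $t\rightarrow0^+$ is an {\em endpoint}.

\section{Real points of prescribed local dimension}\label{sec:real}

Throughout, $f=(f_1,\dots,f_n)$ is a nonzero system of real polynomials of degree at most $d$ in $N$ variables, where $d\geq2$. We put $X=\Var_\bR(f)$ and $F=\frac12\sum f_i^2$.

\begin{theorem}\label{thm:homotopy}
For $y\in\bR^N$ outside a proper algebraic subset, and for all but finitely many $\gamma$ on the complex unit circle, the homotopy
\begin{equation}\label{eq:H}
H(x,t)=\nabla F(x)+t\gamma(x-y)
\end{equation}
has the following properties.
\begin{enumerate}
\item The system $H(x,1)$ has at most $(2d-1)^N$ complex roots, and all of them are nonsingular and trackable.
\item For every $k\geq0$, every local minimizer of $|x-y|$ on $X_k$ is an endpoint. In particular, each connected component of each $X_k$ contains an endpoint.
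\end{enumerate}
\end{theorem}

The case $k=0$ gives the conclusion of \cite[Thm.~5]{H}. Taking $k=\dim C$ shows that each connected component $C$ of $X$ contains an endpoint of local dimension $\dim C$. This endpoint may be singular. The next theorem finds a smooth point beside it.

\begin{theorem}\label{thm:main}
Suppose that $f$ has integer coefficients of size at most $\tau$.
\begin{enumerate}
\item\label{it:dim} A deterministic algorithm computes $\dim X$ in time $(n\tau d^N)^{O(1)}$. In time $(\tau(nd)^N)^{O(1)}$ it computes the dimensions of all nonempty realizations of sign conditions on $f$. These determine the dimension of every semi-algebraic set defined by $f$.
\item\label{it:loc} Given $p\in X$ by a representation of degree and coefficient size at most $\tau$, a deterministic algorithm computes $\dim_pX$ in time $(n\tau d^N)^{O(1)}$.
\item\label{it:smooth} A randomized algorithm returns, in time $(n\tau d^N)^{O(1)}$, a list of pairs $(x,k)$ such that the following holds with probability at least $1-2^{-\tau}$. Each $x$ is a smooth point of $X$ of dimension $k$, and each connected component $C$ of $X$ contains a listed point with $k=\dim C$.
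\end{enumerate}
\end{theorem}

To prove Theorem~\ref{thm:homotopy}, consider
$$\Gamma=\{(x,t,y)\in\bR^N\times(\bR\setminus\{0\})\times\bR^N~|~\nabla F(x)+t(x-y)=0\}.$$
For $t>0$, this describes the critical points of the squared distance to $y$ with a quadratic penalty. The following lemma uses both signs of $t$. Bars denote Euclidean closures.

\begin{lemma}\label{lem:link}
If $y\notin X$ and $p$ is a local minimizer of $|x-y|$ on $X_k$, then $(p,0,y)\in\overline\Gamma$.
\end{lemma}
\begin{proof}
Let $\ell=\dim_pX$, so that $k\leq\ell<N$, and let $B=\{x~|~|x-y|<|p-y|\}$. Choose an open ball $U$ about $p$ such that $\dim(X\cap U)=\ell$, the set $U\cap B$ misses $X_\ell$, and $\nabla F\neq0$ on $U\setminus X$. The last condition can be met since $F$ has finitely many critical values. The Zariski closure of $X\cap U$ has dimension $\ell$ and agrees with $X$ in $U$. Thus $X_\ell\cap U$ is the support of a locally finite mod 2 cycle in $U$.

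Put $e=(y-p)/|y-p|$. Suppose there are $x_i\in U\setminus X$ tending to $p$ for which $e_i=\pm\nabla F(x_i)/|\nabla F(x_i)|$ tends to $e$. With the same signs, set
$$t_i=\pm|\nabla F(x_i)|/|y-p|,\qquad y_i=x_i+|y-p|e_i.$$
Then $(x_i,t_i,y_i)\in\Gamma$ tends to $(p,0,y)$, since $\nabla F(p)=0$.

Otherwise, after shrinking $U$, the projection $e^\perp$ of $e$ to $\nabla F(x)^\perp$ has norm at least $1/c$ on $U\setminus X$, for some $c>0$. The vector field $\xi=e^\perp/|e^\perp|^2$ satisfies
$$\xi\cdot\nabla F=0,\qquad \xi\cdot e=1,\qquad |\xi|\leq c.$$
Fix a small $s>0$ and follow $\xi$ for time $s$ from a point of $U\setminus X$ within $s/2$ of $p$. The trajectory stays in $U$, and it avoids $X$ because $F$ is constant on it. Its final point $x'$ satisfies $(x'-p)\cdot e\geq s/2$ and $|x'-p|\leq(c+1)s$. Hence
$$|x'-y|^2\leq|p-y|^2-s|p-y|+(c+1)^2s^2<|p-y|^2,$$
so $x'\in U\cap B$.

Within $s/2$ of $p$, choose an $(N-\ell)$-disk which meets $X$ only once, transversally, at a smooth point of dimension $\ell$. Move its boundary by the flow, and then cone it off in the convex set $U\cap B$. The result is a compact $(N-\ell)$-cycle in $U$ whose mod 2 intersection number with $X_\ell\cap U$ is $1$. This is impossible, because $N-\ell\geq1$ and $U$ is contractible.
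\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
A subscript $y$ denotes the fiber over $y$. Let $\Sigma$ consist of the $y\in\bR^N$ for which at least one of the following holds:
\begin{enumerate}
\item[(a)] $y\in X$;
\item[(b)] $(\overline\Gamma)_y\neq\overline{\Gamma_y}$;
\item[(c)] $\nabla F(x)+t(x-y)$ has a singular complex root for all $t$ in some open disk.
\end{enumerate}
Each condition defines a semi-algebraic set with empty interior. For (b), apply Hardt's triviality theorem \cite[Thm.~9.3.2]{BCR} to the pair $(\overline\Gamma,\Gamma)$. Over an open set where the pair is trivial, density of $\Gamma$ implies density in each fiber. For (c), the critical values of $(x,t)\mapsto(x+\nabla F(x)/t,t)$ lie in a hypersurface $h(y,t)=0$, and (c) forces $h(y,\cdot)\equiv0$. Thus $\Sigma$ lies in a proper algebraic set.

Fix $y\notin\Sigma$. A constructible subset of $\bC$ is finite or cofinite. So there is a finite set $T\ni0$ outside which the roots of $\nabla F(x)+t(x-y)$ are nonsingular and constant in number. They form a covering of $\bC\setminus T$, with at most $(2d-1)^N$ sheets by B\'ezout's theorem. Item~1 holds whenever the segment $(0,1]\gamma$ misses $T$.

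By Lemma~\ref{lem:link} and the failure of (b), all the local minimizers in Item~2 belong to
\begin{equation}\label{eq:E}
E(y)=\{p\in X~|~(p,0)\in\overline{\Gamma_y}\}.
\end{equation}
Near $t=0$, the covering consists of finitely many Puiseux branches. If $p\in E(y)$, one branch contains a sequence tending to $(p,0)$. That branch has no pole and has constant term $p$. It therefore tends to $p$ along $(0,1]\gamma$, so $p$ is an endpoint. Finally, each connected component of $X_k$ is closed, and is open in $X_k$, so it contains a local minimizer.
\end{proof}

\section{Integrals by continuation}\label{sec:int}

Our integrands will have coefficients with exponentially many digits. We therefore need a running time which is polynomial in the coefficient size as well as in the precision. In this section, $N\geq3$ is odd, $m\geq4$ is even, $1\leq a\leq N$ is an integer, $L=\tau m^N$, and $W=1+\sum x_i^m$.

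\begin{theorem}\label{thm:int}
Let $P,g\in\bQ[x_1,\dots,x_N]$ have coefficient size at most $\tau$, with $\deg P\leq m$ and $\deg g\leq am-N-1$. If $P\geq2^{-\tau}W$ on $\bR^N$, then $\int_{\bR^N}gP^{-a}\,dx$ can be computed deterministically within $2^{-\tau}$ in time $\poly$.
\end{theorem}

Homogenize $P$ and $W$ to degree $m$, and $g$ to the even degree $\ell_a$. The integral becomes $\frac12\int_{\bS^N}g\Omega/P^a$, taken over the real unit sphere. We use the homotopy
$$P_s=W+sP.$$
Call a monomial {\em basic} if all its exponents are at most $m-2$. For each basic $x^\beta$ of degree $\ell_b$, put $\omega_\beta=x^\beta\Omega/P_s^b$. Necessarily $b\leq N$, and there are at most $m^{N+1}$ such forms.

\begin{lemma}\label{lem:reduce}
Allow the coefficients of $P$ to be small polynomials in at most two parameters. There is a small polynomial $\Delta$ in $s$ and the parameters, equal to a nonzero constant at $s=0$, with the following properties.
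\begin{enumerate}
\item There are identities $\Delta x_i^{\ell_{N+1}}=\sum_jh_{ij}\partial_jP_s$ with small $h_{ij}$.
\item If $b\leq N+1$ and $g$ is small and homogeneous of degree $\ell_b$ in $x$, then, where $\Delta\neq0$, the form $g\Omega/P_s^b$ equals $\Delta^{-1}\sum c_\beta\omega_\beta$ modulo exact forms. The $c_\beta$ are small polynomials in $s$ and the parameters.
\end{enumerate}
The polynomials $\Delta$ and $c_\beta$ can be computed in time $\poly$.
\end{lemma}
\begin{proof}
Write each nonbasic monomial as $x^\alpha x_i^{m-1}$ with $i$ least possible. On forms of degree $\ell_b$, consider the linear map which fixes basic monomials and sends $x^\alpha x_i^{m-1}$ to $x^\alpha\partial_iP_s$. Its matrix has order $m^{O(N)}$ and, at $s=0$, is diagonal with entries $1$ and $m$. Let $\Delta$ be the product of these determinants for $b\leq N+1$.

Cramer's rule writes any form of degree $\ell_b$ as a combination of basic monomials plus $\sum h_i\partial_iP_s$. No monomial of degree $\ell_{N+1}$ is basic, which gives Item~1. For Item~2, lower $b$ by (H1) and repeat. Each determinant is used at most once, and all monomials of degree $\ell_1$ are basic. Determinants of order $\poly$ with small entries in at most three variables are small and can be computed in time $\poly$.
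\end{proof}

For the rest of this section there are no parameters. Reducing $\partial_s\omega_\beta$ gives a matrix $M(s)$, with $\Delta M$ small, such that $\partial_s\omega=M\omega$ modulo exact forms. The entries of $M$ may be as large as $2^\poly$, so Gronwall's inequality is too weak to control the solutions. Hodge theory gives a much better bound.

\begin{lemma}\label{lem:stable}
Let $s_0\in\bQ(i)$ have size $\poly$, let $\rho\leq2^\poly$, and suppose $\Delta$ has no root in $|s-s_0|<4\rho$. The matrix solution of $T'=MT$, $T(s_0)=I$, has norm at most $2^\poly$ on $|s-s_0|\leq2\rho$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:reduce}, the hypersurfaces $Y_s=\{P_s=0\}$ are smooth over the larger disk. Put $e_\beta(s)=\Res\omega_\beta$. In each degree $\ell_b$, the basic monomials span the Jacobian ring, whose Hilbert function is that of $W$. So the $e_\beta(s)$ form a basis, by (H1).

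We first bound their norms on the smaller disk. Factoring $\Delta$ gives $|\Delta(s)|\geq2^{-\deg\Delta}|\Delta(s_0)|\geq2^{-\poly}$. Item~1 of Lemma~\ref{lem:reduce} then gives $|\nabla P_s|\geq2^{-\poly}$ on the unit sphere of $\bC^{N+1}$. For a unit root $x$ of $P_s$, set $\xi(x)=\overline{\nabla P_s(x)}/|\nabla P_s(x)|^2$, where the bar is complex conjugation. Taylor's formula gives $\epsilon=2^{-\poly}$ such that
$$|P_s(x+\zeta\xi(x))|\geq|\zeta|/2\quad\hbox{for }|\zeta|\leq\epsilon.$$
The circle $\{[x+\zeta\xi(x)]~|~|\zeta|=\epsilon\}$ depends only on $[x]$. Shrinking $\epsilon$ deforms these circles, outside $Y_s$, to the boundary of a tubular neighborhood. Integrating $\omega_\beta$ along them therefore gives a closed representative of $2\pi i\,e_\beta(s)$. The derivatives of $\xi$, the coefficients of $\omega_\beta$ on the circles, and the volume of $Y_s$ are all at most $2^\poly$. Hence
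\begin{equation}\label{eq:upper}
\|e_\beta(s)\|\leq2^\poly.
\end{equation}

Next let $G$ be the nonsingular matrix of products $\langle e_\beta(s_0),e_{\beta'}(s_0)\rangle$. By (H2), $G$ is block antitriangular, and each antidiagonal block is $c_b$ times a matrix of values of $\lambda$. These values lie in $\bQ(i)$ and have size $\poly$, by Cramer's rule. Thus $|\det G|\geq2^{-\poly}$. By (\ref{eq:upper}), the entries of $G$, and then those of $G^{-1}$, are at most $2^\poly$. Pairing with the $e_{\beta'}(s_0)$ shows that every complex vector $z$ satisfies
\begin{equation}\label{eq:lower}
|z|\leq2^\poly\Big\|\sum z_\beta e_\beta(s_0)\Big\|.
\end{equation}
The flat transport of $e_\beta(s)$ to $s_0$ is $\sum_{\beta'}T_{\beta\beta'}(s)e_{\beta'}(s_0)$. Its norm is at most $2^\poly$ by (\ref{eq:upper}) and (H3). Now (\ref{eq:lower}) bounds each row of $T(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
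If ${\rm Re}\,s\geq0$, then ${\rm Re}\,P_s>0$ on $\bS^N$. By Stokes' theorem, the integrals $I_\beta(s)=\int_{\bS^N}\omega_\beta$ satisfy $I'=MI$ there, away from the roots of $\Delta$. Polar coordinates give the start values
$$I_\beta(0)=\frac m{(b-1)!}\prod_{i=0}^N\int_\bR x^{\beta_i}e^{-x^m}dx.$$
Each factor is $0$ or $2/m$ times the gamma function at $(\beta_i+1)/m$, so it can be computed to $\poly$ digits in time $\poly$.

We choose the path by a deterministic version of the gamma trick of \cite{MS}. Let $\delta=1+\deg\Delta$. The rays through $\gamma=1+ik/\delta$, for $0\leq k\leq\delta$, are separated by angles of at least $1/(2\delta)$. One of them thus makes an angle of at least $1/(4\delta)$ with every root of $\Delta$. The roots have modulus at least $2^{-\poly}$. By approximating them, we find in time $\poly$ a ray for which all these angles are at least $1/(5\delta)$. Each $s$ on this ray has distance at least $|s|/(10\delta)$ from the roots. Put
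$$s_0=0,\qquad s_1=2^{-\poly}\gamma,\qquad s_{l+1}=\Big(1+\frac1{40\delta}\Big)s_l\quad(l\geq1).$$
Since $P\geq2^{-\tau}W$ and $|P+W/s|\geq P$ on $\bS^N$,
$$\Big|\int_{\bS^N}\frac{g\Omega}{P^a}-s^a\int_{\bS^N}\frac{g\Omega}{P_s^a}\Big|\leq\frac{2^\poly}{|s|}.$$
After $\poly$ steps we reach a point $s$ where this is less than $2^{-\tau-1}$. All points visited have size $\poly$. By Lemma~\ref{lem:reduce}, it remains to compute $I(s)$ to $\poly$ digits.

Lemma~\ref{lem:stable} applies at each $s_l$ with $\rho=|s_{l+1}-s_l|$. By Cauchy's inequality, the $k$th term of the Taylor series of $T$ at $s_l$, evaluated at $s_{l+1}$, is at most $2^{\poly-k}$. The first $\poly$ terms can be computed exactly in time $\poly$, because $T^{(k)}=\Delta^{-k}M_kT$ with
$$M_0=I,\qquad M_{k+1}=\Delta M_k'-k\Delta'M_k+M_k\Delta M.$$
Finally, $I(s)$ is obtained from $I(0)$ by multiplying $\poly$ matrices, each of norm at most $2^\poly$. This loses only $\poly$ digits.
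\end{proof}

\section{Volumes of projections}\label{sec:vol}

In this section $f$ has integer coefficients of size at most $\tau$, and $L=\tau(nd)^N$. Let $u$ denote a choice of $j\geq1$ coordinates, and let $S_u$ be the fiber of a set $S$ over $u$. If $S$ is semi-algebraic and $\dim S\leq j$, almost all fibers are finite, and we put
$$\nu(u)=\#S_u,\qquad v(S)=\int_{\bR^j}\nu(u)\,du.$$
Then $\dim S=j$ exactly when $v(S)>0$ for some choice of the $j$ coordinates.

\begin{theorem}\label{thm:vol}
Let $S\subset[-2^\tau,2^\tau]^N$ be the realization of a sign condition on $f$, with $\dim S\leq j$.
\begin{enumerate}
\item The number $v(S)$ can be computed deterministically within $2^{-\tau}$ in time $\poly$.
\item Either $v(S)=0$ or $v(S)\geq2^{-\poly}$.
\end{enumerate}
\end{theorem}

Higher precision in Item~1 is obtained by increasing $\tau$. We begin with three normalizations. If $j$ is odd, replace $S$ by $S\times(0,1)$ and add the new coordinate to $u$. Scale $S$ into the open unit ball. Then lift it to the open upper unit hemisphere, using one more coordinate. These steps add $O(1)$ variables and polynomials and multiply $v(S)$ by a known rational number of size $\poly$. So we assume that $j$ is even and that $S$ lies on the unit sphere.

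We next express $\nu$ using compact algebraic sets. List the realizable sign conditions by (E2). The functions $\sigma\mapsto\sigma^\alpha$, for $\alpha\in\{0,1,2\}^n$, span all functions on this list. To find a basis, start with $1$ and, for $i=1,\dots,n$, multiply the current basis by $1,\sigma_i,\sigma_i^2$ and discard dependent functions. In time $\poly$, this writes the indicator function of $S$ as a rational combination of the functions ${\rm sign}(f^\alpha)$.

Let $h$ be $0$ or one of these $f^\alpha$, scaled so that $|h|\leq1$ on the unit sphere. With $e=4nd+4$ and new variables $z$, put
$$F_h=(|x|^2-1)^2+(z_1^2-h(x))^2+\sum_{i\geq3}z_i^2+(|x|^2+|z|^2-3)^{e/2}.$$
Write $(x,z)=(u,w)$ with $w\in\bR^q$. Choose the number of variables $z$, at least two, so that $q=O(N)$ is odd and $q\geq j+1$. The compact set $Z_h=\Var_\bR(F_h)$ has $2+2\,{\rm sign}\,h(x)$ points over each $x$ on the unit sphere, and none elsewhere. Additivity of $\chi$ gives
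\begin{equation}\label{eq:nu}
\nu(u)=\sum_hc_h\chi_h(u)\quad\hbox{for almost all }u,\qquad\chi_h(u)=\chi((Z_h)_u),
\end{equation}
with $\poly$ many computable rational numbers $c_h$ of size $\poly$.

The following is an instance of Kronecker's integral for the degree. For $0<t\leq1$, set $a=(q+1)/2$ and
$$\Phi=(F_h-t,\nabla_wF_h),\qquad P_h=|\Phi|^2,\qquad g_h=-\det(\Phi,\partial_{w_1}\Phi,\dots,\partial_{w_q}\Phi),$$
$$\chi_h^t(u)=\frac1{|\bS^q|}\int_{\bR^q}g_hP_h^{-a}\,dw.$$

\begin{lemma}\label{lem:kron}
For every $u$, we have $\int|g_h|P_h^{-a}dw\leq|\bS^q|e^q$. If $|u|>2$, then $\chi_h^t(u)=0$. If $F_h(u,\cdot)$ has no critical value in $(0,t]$, then $\chi_h^t(u)=\chi_h(u)$.
\end{lemma}
\begin{proof}
Up to sign, $g_hP_h^{-a}$ is the Jacobian of $w\mapsto\Phi/|\Phi|\in\bS^q$. The regular preimages of a point are nonsingular roots of $q$ equations of degree at most $e$. The area formula and B\'ezout's theorem give the first claim.

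If $t$ is not a critical value, then $\Phi$ does not vanish, and $\Phi/|\Phi|$ tends to $(1,0,\dots,0)$ as $w\rightarrow\infty$. So $\chi_h^t(u)$ is a mapping degree, and we compute it near $(-1,0,\dots,0)$. In the chart $\nabla_wF_h/(t-F_h)$, it is the degree of $\nabla_wF_h$ on $\{F_h<t\}$. By the Poincar\'e--Hopf theorem, this is the Euler characteristic of $\{w~|~F_h(u,w)\leq t\}$. That set is empty if $|u|>2$. If there is no critical value in $(0,t]$, it is homotopy equivalent to $(Z_h)_u$ \cite{Durfee}.
\end{proof}

In particular, $\chi_h^t\rightarrow\chi_h$ pointwise as $t\rightarrow0^+$, both are bounded by $e^q$, and $\nu\leq2^\poly$ almost everywhere. Put $N'=j+q$, which is odd. We have
\begin{equation}\label{eq:deg}
\deg P_h=2e,\qquad\deg g_h\leq e+q(e-2)\leq2ae-N'-1.
\end{equation}
For $|(u,w)|\geq3$, we have $F_h-t\geq(|(u,w)|^2/2)^{e/2}$, and so
\begin{equation}\label{eq:tail}
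|g_h|P_h^{-a}\leq2^\poly|(u,w)|^{-N'-1}.
\end{equation}
Together with Lemma~\ref{lem:kron}, this shows that $g_hP_h^{-a}$ is integrable on $\bR^{N'}$.

\begin{lemma}\label{lem:crit}
Let $G(u,w)$ have degree at most $2e$ and coefficient size $\poly$. Given $B\leq\poly$ and $1\leq R\leq2^\poly$, there is $\epsilon=2^{-\poly}$, depending only on these bounds, such that the $u\in[-R,R]^j$ for which $G(u,\cdot)$ has a critical value in $(0,\epsilon]$ form a set of measure at most $2^{-B}$.
\end{lemma}
\begin{proof}
The pairs $(u,c)$ with $c$ a critical value are defined by a short formula. Each $u$ has finitely many critical values. By (E1), the pairs lie in the zero sets of $2^\poly$ nonzero small integer polynomials $p(u,c)$. Divide each by a power of $c$ so that $p(u,0)\not\equiv0$. A root with $u\in[-R,R]^j$ and $0<c\leq\epsilon$ has $|p(u,0)|\leq2^\poly\epsilon$. On the other hand, $\sup_{[-1,1]^j}|p(u,0)|\geq2^{-\deg p}$, as one sees from a Fourier coefficient of top degree after substituting $u_i=\cos\phi_i$. Apply the first bound in (E5) and sum over $p$.
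\end{proof}

The lower bound on $v(S)$ comes from comparing $\nu$ with its translates. For $r>0$, define
$$K_r(u)=\frac{\kappa\,r^{2a-j}}{(r^2+|u|^2)^a},\qquad A(r)=\iint\nu(u)\nu(u')K_r(u-u')\,du\,du',$$
where $\kappa=\pi^{-j/2}(a-1)!/(a-1-j/2)!$, so that $\int K_r=1$. At a fixed $r$, the function $A$ has an upper bound quadratic in $v(S)$, while its limit at $0$ is at least $v(S)$. The next lemma connects these two facts. Let $\theta=r\,d/dr$.

\begin{lemma}\label{lem:ode}
There is an equation $\sum_ib_i(r)\theta^iA=0$ on $r>0$, of order $\poly$, in which the $b_i$ are small integer polynomials and not all $b_i(0)$ are zero.
\end{lemma}
\begin{proof}
For each pair $h,h'$ in (\ref{eq:nu}), consider
$$P_{hh'}=P_h(u,w)P_{h'}(u',w')(r^2+|u-u'|^2)(1+\zeta^2).$$
This is a nonnegative polynomial of degree $m=4e+4$ in $2N'+1$ variables, with parameters $r$ and $t$. The variable $\zeta$ only serves to make the number of variables odd. For $s>0$, put
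$$J(r,t,s)=\sum_{h,h'}c_hc_{h'}\int_{\bR^{2N'+1}}\frac{g_h(u,w)g_{h'}(u',w')}{(W+sP_{hh'})^a}.$$
By (\ref{eq:deg}), Lemma~\ref{lem:reduce} applies to each term. Let $I$ list the integrals of the forms $\omega_\beta$ over the sphere, for all pairs. Let $\mu\leq\poly$ be its length, and let $\Delta$ be the product of the denominators for all pairs. Then $\Delta J$ and the entries of $\Delta\,\partial_rI$ are combinations of the entries of $I$ with small coefficients in $\bQ[r,t,s]$. By induction, so is $\Delta^{i+1}\partial_r^iJ$ for $0\leq i\leq\mu$. Cramer's rule gives a nontrivial relation
$$\sum_{i=0}^\mu p_i(r,t,s)\,\partial_r^iJ=0$$
with small integer polynomials $p_i$. By continuity, it also holds where $\Delta=0$.

By dominated convergence and Lemma~\ref{lem:kron}, $\lim_{t\rightarrow0^+}\lim_{s\rightarrow\infty}s^aJ$ is a nonzero constant multiple of $r^{j-2a}A(r)$. Both convergences are locally bounded in $r>0$, so they hold for distributions in $r$. Multiply the relation by $s^a$, divide by the highest power of $s$ occurring in the $p_i$, and let $s\rightarrow\infty$. Then divide by the lowest power of $t$ remaining, and let $t\rightarrow0^+$. We obtain a nonzero operator with small integer coefficients which annihilates the smooth function $r^{j-2a}A$. Rewrite it as an operator on $A$ in terms of $\theta$, and multiply by a suitable power of $r$.
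\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
For Item~1, by (\ref{eq:nu}) it suffices to compute each $\int\chi_h\,du$ to $\poly$ digits. We choose four rational numbers in turn. Each has size $\poly$ and contributes an error below the tolerance.
\begin{enumerate}
\item Choose $t$ by Lemma~\ref{lem:crit} for $F_h$ on $[-2,2]^j$. By Lemma~\ref{lem:kron}, we may replace $\int\chi_h\,du$ by $|\bS^q|^{-1}\iint g_hP_h^{-a}\,du\,dw$.
\item Choose $R$ by (\ref{eq:tail}) so that the integral of $|g_h|P_h^{-a}$ outside $[-R,R]^{N'}$ is negligible.
\item Choose $\epsilon$ by Lemma~\ref{lem:crit} for $P_h$ on $[-R,R]^j$. By Lemma~\ref{lem:kron}, the exceptional $u$ from this step and the first contribute negligibly to the integral of $|g_h|P_h^{-a}$. For every other $u\in[-R,R]^j$, the function $P_h(u,\cdot)$ is positive and proper. Its minimum is a critical value and so exceeds $\epsilon$.
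\item Let $W$ be as in Theorem~\ref{thm:int}, with $m=2e$ and $N'$ variables. On the part of $[-R,R]^{N'}$ which remains,
$$0\leq P_h^{-a}-(P_h+\eta W)^{-a}\leq a\eta W\epsilon^{-a-1}.$$
Choose $\eta>0$ so that the resulting error is negligible.
\end{enumerate}
Since $P_h+\eta W\geq P_h$, the discarded regions also contribute negligibly to the integral of $g_h(P_h+\eta W)^{-a}$ over $\bR^{N'}$. By (\ref{eq:deg}), Theorem~\ref{thm:int} computes this integral.

For Item~2, suppose $v=v(S)>0$ and put $V=\int\nu^2$. As $\nu$ takes nonnegative integer values, $V\geq v$. The function $c(u)=\int\nu(u')\nu(u'+u)\,du'$ is continuous, with $0\leq c\leq c(0)=V$ and $\int c=v^2$. Moreover, $\theta^iA=\int c\,\theta^iK_r$.

With $\xi=r^2/(r^2+|u|^2)\in[0,1]$, we have $\theta K_r=(2a-j-2a\xi)K_r$ and $\theta\xi=2\xi(1-\xi)$. Thus $|\theta^iK_r|\leq2^\poly K_r$ for $i\leq\poly$, which gives
\begin{equation}\label{eq:two}
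|\theta^iA(r)|\leq2^\poly V\qquad\hbox{and}\qquad|\theta^iA(r)|\leq2^\poly r^{-j}v^2.
\end{equation}
Also $\theta^iK_r(u)=r^{-j}k_i(u/r)$ for an integrable function $k_i$, with $\int k_0=1$ and $\int k_i=0$ for $i\geq1$. So, as $r\rightarrow0^+$,
\begin{equation}\label{eq:lim}
A\rightarrow V\qquad\hbox{and}\qquad\theta^iA\rightarrow0\quad(i\geq1).
\end{equation}

Write $\sum b_i(0)\theta^i=\theta^l\psi(\theta)$, where $\psi(0)$ is a nonzero integer. Lemma~\ref{lem:ode} and the first bound in (\ref{eq:two}) give
$$|\theta^l\psi(\theta)A(r)|\leq CrV\qquad(0<r\leq1)$$
for some $1\leq C\leq2^\poly$. By (\ref{eq:lim}), $l\geq1$. The function $\phi=\psi(\theta)A-\psi(0)V$ and all its $\theta$-derivatives tend to $0$ at $0$. Integrating $l$ times against $dr/r$ gives $|\phi(r)|\leq CrV$. At $r=1/(2C)$, the second bound in (\ref{eq:two}) now yields
$$v/2\leq V/2\leq|\psi(\theta)A(r)|\leq2^\poly v^2.$$
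Hence $v\geq2^{-\poly}$.
\end{proof}

\section{An algorithm}\label{sec:alg}

To restrict $X$ to a box $Q=\prod[a_i,b_i]$, we use the compact algebraic set
$$X_Q=\{(x,z)\in\bR^{2N}~|~F(x)=0,~z_i^2=(x_i-a_i)(b_i-x_i)\hbox{ for all }i\}.$$
It is defined by one sum of squares of degree $O(d)$ and has the dimension of $X\cap Q$. For a cube $Q$, let $2Q$ and $3Q$ be its concentric dilations. In the following procedure $L=n\tau d^N$, and $E(y)$ is the set of endpoints defined in (\ref{eq:E}). The procedure stops with failure if a step cannot be carried out or its time bound is exceeded.

\begin{description}
\item[Procedure SmoothPoints$(f,\tau)$]
\item[Input] An integer polynomial system $f$ with coefficient size at most $\tau$.
\item[Output] A list as in Item~\ref{it:smooth} of Theorem~\ref{thm:main}.
\item[Begin]\
\begin{enumerate}
\item Choose $y$ uniformly from $\{1,\dots,2^\poly\}^N$.
\item Cover $E(y)$ by closed rational cubes of side $2^{-\poly}$, each meeting $E(y)$.
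\item For each cube $Q$, compute $k=\dim X_{2Q}$. Discard $Q$ unless $\dim X_{3Q}=k$.
\item For each remaining $Q$ with $k=0$, compute $x\in X\cap2Q$ and list $(x,0)$.
\item For each remaining $Q$ with $k\geq1$:
\begin{enumerate}
\item Find $k$ of the coordinates of $x$, denoted $u$, for which $v(X_{2Q})>0$.
\item Starting from $2Q$, bisect $b=\poly$ times in each of these coordinates. Each time, keep a half $Q'$ with probability proportional to $v(X_{Q'})$.
\item Compute $x\in X\cap2Q$ whose coordinates $u$ are those of the center of the final box, and list $(x,k)$.
\end{enumerate}
\end{enumerate}
\item[Return] the list.
\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\em Item~\ref{it:dim}.} List the nonempty realizations by (E2). Inverse stereographic projection maps each homeomorphically onto a subset $S$ of the unit sphere in $\bR^{N+1}$. The set $S$ realizes a sign condition on $n+2$ polynomials of degree at most $d$. For $j=N,N-1,\dots,1$, knowing that $\dim S\leq j$, compute $v(S)$ for every choice of $j$ coordinates, within a quarter of the lower bound in Theorem~\ref{thm:vol}. This decides which of these numbers vanish. Return the first $j$ for which one is nonzero, and return $0$ if there is none. At most $2^{N+1}$ volumes are computed. For $\dim X$, apply this to the single polynomial $2F$.

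{\em Item~\ref{it:loc}.} By \cite[Thm.~2.5 and Prop.~3.3]{LS}, the dimension of $X\cap\{|x-p|^2=c\}$ is locally constant in $c>0$ outside a finite set. That set consists of the limits of critical values of $|x-p|^2$ on $\{F=\epsilon\}$ as $\epsilon\rightarrow0^+$. It is defined by the short formula
$$\forall\epsilon>0~\exists(x,\lambda):\quad0<F(x)<\epsilon,\quad x-p=\lambda\nabla F(x),\quad(|x-p|^2-c)^2<\epsilon.$$
Apply (E1) with $p$ and $c$ free. At our point $p$, each exceptional $c$ is a root of some $h(p,\cdot)\not\equiv0$ with $h$ small. The coordinates of $p$ generate a field of degree at most $\tau$ and have logarithmic height $\poly$. Liouville's inequality and Cauchy's root bound give $c>\rho^2$, for a known $\rho=2^{-\poly}$. The spheres about $p$ of radius at most $\rho$ thus all meet $X$ in the same dimension. So do the balls, and for them this dimension is $\dim_pX$. Apply Item~\ref{it:dim} to $X_Q$, where $Q$ is a rational cube inside the ball of radius $\rho$ with $p$ in its interior.

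{\em Item~\ref{it:smooth}.} The set $\Sigma$ in the proof of Theorem~\ref{thm:homotopy} satisfies the hypotheses of (E3), so it lies in a hypersurface of degree $2^\poly$. By the Schwartz--Zippel lemma, Step~1 avoids $\Sigma$ with probability at least $1-2^{-\tau-1}$. Assume that it does. Then $|E(y)|\leq(2d-1)^N$.

The finitely many numbers $|p|^2$ with $p\in E(y)$ are defined by the short formula
$$\forall\epsilon>0~\exists(x,t)\in\Gamma_y:\quad F(x)+t^2+(|x|^2-c)^2<\epsilon.$$
By (E1), they are at most $2^\poly$. By compactness, a closed cube $Q$ meets $E(y)$ exactly when
$$\forall\epsilon>0~\exists(p,z)\in X_Q~\exists(x,t)\in\Gamma_y:\quad|x-p|^2+t^2<\epsilon,$$
which is a short sentence. For Step~2, repeatedly subdivide a bounding cube and keep the cubes meeting $E(y)$. There are $\poly$ levels, with at most $2^N|E(y)|$ cubes kept at each.

By (E4), we can make the cubes so small that each $3Q$ meets only one connected component of $X$. Let $C$ be a component and $k=\dim C$. The nonempty set $C\cap X_k$ is a union of components of $X_k$, so it contains some $p\in E(y)$. If $p\in Q$, then $p$ is interior to $2Q$, and $X\cap3Q\subset C$. Hence $\dim X_{2Q}=\dim X_{3Q}=k$, and $Q$ survives Step~3. It remains to show that every surviving cube yields a smooth point of the listed dimension. For $k=0$, this holds because $X\cap3Q$ is finite.

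Let $k\geq1$ and $v=v(X_{2Q})$. Apply (E3) to $X\cap2Q$ and $X\cap3Q$, and let $h(u)$ be the product of the two polynomials obtained. Call $v(X_{Q'})$ the mass of $Q'$. Mass is additive under the bisections in Step~5(b), since they preserve the number of points in almost every fiber. With exact probabilities, a final box would therefore be chosen with probability equal to its mass divided by $v$.

Call a final box {\em bad} if its projection meets $\Var_\bR(h)$. Since $\nu\leq2^\poly$, (E5) bounds the total mass of the bad boxes by $2^{\poly-b}$. By Theorem~\ref{thm:vol}, $v\geq2^{-\poly}$. Neither occurrence of $\poly$ depends on $b$. Given $\epsilon=2^{-\poly}$, we can thus choose $b=\poly$ so that the bad boxes have total probability at most $\epsilon$. The boxes of mass less than $\epsilon v2^{-kb}$ also have total probability at most $\epsilon$. Every other box is reached through boxes of at least this mass. Working with $\poly$ digits therefore changes its probability by a relative error of at most $\epsilon$. With probability at least $1-3\epsilon$, the final box has positive mass and is not bad.

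Over a neighborhood of the projection of such a box, $X\cap2Q$ and $X\cap3Q$ are finite disjoint unions of analytic graphs, and the first union is nonempty. So the point in Step~5(c) exists, and it is computed by applying (E2) to a slice of $X_{2Q}$. It is interior to $3Q$, and hence is a smooth point of $X$ of dimension $k$. Taking $\epsilon$ to be $2^{-\tau}/6$ divided by the number of cubes completes the proof.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The Whitney umbrella}

For $f=x_1^2-x_2^2x_3$, the set $X$ is connected and $X_2=X\cap\{x_3\geq0\}$. If $y$ is near $(0,0,-1)$, the point of $X$ nearest to $y$ is $(0,0,y_3)$. This point meets the requirement of one sample per connected component, yet $X$ is a smooth curve near it. For generic $y$, Theorem~\ref{thm:homotopy} also guarantees an endpoint on $X_2$, and {\bf SmoothPoints} returns a point near which $X$ is a surface.

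\subsection{Sharpness of the exponents}

The system $f_i=(x_i-1)\cdots(x_i-d)$, for $1\leq i\leq N$, has $d^N$ isolated real roots. The output size thus forces an exponent at least linear in $N$ in Item~\ref{it:smooth} of Theorem~\ref{thm:main}.

For $N\geq3$, the equations
$$2^\tau x_1=1,\qquad x_{i+1}=x_i^d\quad(1\leq i\leq N-3),\qquad x_{N-1}^2+x_N^2=x_{N-2}^2$$
define a circle, which is also the zero set of one sum of squares. With $u=x_N$, it has $v=4\cdot2^{-\tau d^{N-3}}$. For algebraic sets, the bound in Item~2 of Theorem~\ref{thm:vol} is therefore sharp up to the constant hidden in $\poly$.

\section{Conclusion}

One critical point homotopy reaches the top-dimensional part of every connected component of a real algebraic set. Continuation of integrals then gives the dimension and a smooth point, with an exponent linear in the number of variables. The complexity results concern integer input and bit operations. They give no bound on arithmetic operations over an arbitrary real closed field, and we have neither optimized the constants nor implemented the method. We leave open whether the smooth points can be found deterministically, and whether one can be found on every irreducible component of $X$ within the same time bound.

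\end{document}
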